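\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\def\R{{\bf R}}
\def\Z{{\bf Z}}
\def\N{{\bf N}}
\def\Q{{\bf Q}}
\def\F{{\bf F}}
\def\CP{{\bf CP}}
\def\HP{{\bf HP}}
\def\CaP{{\bf CaP}}
\def\Lm{\Lambda}
\def\Om{\Omega}
\def\ep{\epsilon}
\def\cH{{\cal H}}
\def\tr{{\rm tr}}
\def\hb{\vrule height0.18cm width0.14cm $\,$}
\numberwithin{equation}{section}

\title{The Berger conjecture for the three-sphere\\ and for projective planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
{\it Let $M$ be a closed manifold homotopy equivalent to $S^3$, $\CP^2$, $\CP^3$, $\HP^2$ or $\CaP^2$. If all geodesics of a Riemannian metric on $M$ are closed, then all prime closed geodesics have the same length. Together with earlier results, this proves Berger's conjecture for every sphere and in every dimension up to seven.}
\end{abstract}

\section{Introduction and main result}

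Let $(M,g)$ be a closed connected Riemannian manifold. The $m$-th {\it iterate} of a closed geodesic $c:S^1=\R/\Z\to M$ is $c^m(s)=c(ms)$, and $c$ is {\it prime} when it is not a proper iterate. The metric is called {\it Besse} if every geodesic is closed. It is called {\it Zoll} if, in addition, all prime closed geodesics have the same length. By Wadsley's theorem \cite{Wad75}, the geodesics of a Besse metric have a common period, but some of them might close up earlier.

The basic examples are the compact rank one symmetric spaces, and spheres carry many other Zoll metrics (cf. \cite{Bes78}). By work going back to Bott and Samelson, a simply connected Besse manifold has the integral cohomology ring of a compact rank one symmetric space (cf. Chapter 7 of \cite{Bes78} and \cite{FLS15}):
\begin{equation}\label{1.1}
H^*(M;\Z)\cong\Z[x]/(x^{n+1}),\qquad \deg x=d,\qquad \dim M=N=dn .
\end{equation}
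The models are $S^d$ $(n=1)$, $\CP^n$ $(d=2)$, $\HP^n$ $(d=4)$ and $\CaP^2$ $(d=8,\ n=2)$. The following conjecture is due to Berger (cf. \cite{RW17}).

\medskip

{\bf Conjecture A.} {\it Every Besse metric on a simply connected manifold is Zoll.}

\medskip

Lens spaces show that simple connectivity is needed. Reversibility is needed too: Katok's irreversible Finsler metrics with rational parameters have only closed geodesics, of several different lengths (cf. \cite{Zil82}). Gromoll and Grove \cite{GG81} proved the conjecture for $S^2$. Radeschi and Wilking \cite{RW17} proved it for topological spheres of dimension at least four. To our knowledge, it has remained open for $S^3$ and for every simply connected manifold other than a sphere. We prove the following.

\medskip

{\bf Theorem 1.1.} {\it Let $M$ be a closed manifold homotopy equivalent to $S^3$, $\CP^2$, $\CP^3$, $\HP^2$ or $\CaP^2$. Then every Besse metric on $M$ is Zoll.}

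\medskip

A simply connected manifold of dimension at most seven which satisfies (\ref{1.1}) is a topological sphere, or is homotopy equivalent to $\CP^2$ or $\CP^3$. So Theorem 1.1, \cite{GG81} and \cite{RW17} give

\medskip

{\bf Corollary 1.2.} {\it Conjecture A holds for all spheres, and for all closed simply connected manifolds of dimension at most seven.}

\medskip

We do not prove Conjecture A in full. It remains open for $\CP^n$ with $n\ge4$, for $\HP^n$ with $n\ge3$, and for manifolds which satisfy (\ref{1.1}) without being homotopy equivalent to a model.

Our starting point is the argument of Duan and Xie \cite{DX22} for bumpy metrics with finitely many prime closed geodesics, all elliptic. There the indices have a single parity, so the Morse inequalities become identities, and the identities are evaluated at a common index jump. For a Besse metric the rational identities were established in \cite{RW17}, and an exact common jump occurs at every common period. We prove the identities at these jumps with {\it integer} coefficients, and then carry them down to all levels by Smith theory. The result is that the energy is equivariantly perfect over $\Z$ (Claim 3 below). This holds for every model of dimension at least three. As in \cite{RW17}, we then study the critical manifold of least index, on which $O(2)$ acts freely.

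Comparing a level with its $p$-th multiple by Smith theory is an idea of Shelukhin \cite{She22}, which \c{C}ineli, Ginzburg and G\"urel \cite{CGG24} combined with index recurrence. Claim 1 adapts the local product computations of Goresky and Hingston \cite{GH09}. The weights used for $\CP^n$ are modelled on those of Hesselholt and Madsen \cite{HM97}.

Section 2 collects the Morse theory, the index formula and the loop space cohomology that we need. Theorem 1.1 is proved in Section 3. We write $\Z_p$ for the cyclic group and $\F_p$ for the field of order $p$, $\Z_{(p)}$ for the integers localized at $p$, and $[a]$ for the integer part of $a$. For $M$ as in (\ref{1.1}) we put
\begin{equation}\label{1.2}
D=N+d-2,\qquad I_L=(L-1)D+d-1\quad(L\ge1).
\end{equation}

\section{Morse theory and index iteration theory of Besse metrics}

\subsection{Morse theory}

Let $\Lm$ be the space of $H^1$ loops in $M$. We call $|\gamma|=(\int_0^1|\dot\gamma|^2)^{1/2}$ the {\it level} of $\gamma$; for a geodesic it is the length. Put
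$$\Lm^t=\{|\gamma|\le t\},\qquad \Lm^{t-}=\{|\gamma|<t\},\qquad\Lm^\infty=\Lm,$$
so that $\Lm^0=M$. The same notation is used for other path spaces. The group $O(2)$ acts on $\Lm$. It is generated by $S^1$ and the reversal $(\iota\gamma)(s)=\gamma(-s)$. No non-constant closed geodesic is a rotation of its own reverse.

\medskip

{\bf Proposition 2.1.} (cf. \cite{Wad75}, \cite{Wil01}, \cite{RW17}) {\it The energy of a Besse metric is a Morse--Bott function with discrete critical levels. Its critical set at level $t>0$ is the fixed set of the time-$t$ geodesic flow on $T^1M$, whose components are closed contact submanifolds. Up to equivariant homotopy, $\Lm^t$ is obtained from $\Lm^{t-}$ by attaching the negative disc bundles of these components.}

\medskip

{\bf Theorem 2.2.} (cf. \cite{RW17}) {\it For a simply connected Besse manifold, all negative bundles are orientable, and $H^*_{S^1}(\Lm,\Lm^0;\Q)\to H^*_{S^1}(\Lm^t,\Lm^0;\Q)$ is onto for every $t$.}

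\medskip

By the Thom isomorphism, the cohomology of $(\Lm^t,\Lm^{t-})$ is the sum of the cohomologies of the critical components at level $t$, each shifted by its index. We write $H_\iota^*$ for cohomology equivariant under $\{1,\iota\}$, with coefficients in $\F_2$. Let $u\in H^2(BS^1)$ and $w\in H^1(B\Z_2;\F_2)$ be the generators. The Gysin sequence of an $S^1$-pair $Z$ is
\begin{equation}\label{2.1}
\cdots\to H^{j-2}_{S^1}(Z)\xrightarrow{u}H^j_{S^1}(Z)\to H^j(Z)\xrightarrow{\tr}H^{j-1}_{S^1}(Z)\xrightarrow{u}\cdots .
\end{equation}

{\bf Proposition 2.3.} (cf. \cite{Bre72}) {\it (i) Let $Z$ be a finite $S^1$-CW pair and $p$ a prime. After inverting $u$, restriction to $Z^{\Z_p}$ is an isomorphism in $H^*_{S^1}(\,\cdot\,;\Z_{(p)})$ and in $H^*_{\Z_p}(\,\cdot\,;\F_p)$.

(ii) $\Z_2\times\Z_2$ cannot act freely on a closed manifold which is an $\F_2$-homology sphere.}

\medskip

The $p$-fold iteration identifies $(\Lm^t,\Lm^s)$ with the $\Z_p$-fixed set of $(\Lm^{pt},\Lm^{ps})$.

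\subsection{Index iteration}

Let $i(c)$, $\nu(c)$ and $\hat i(c)$ be the index, nullity and mean index of a closed geodesic. For a Besse metric the linearized Poincar\'e map has finite order, so it is a direct sum of rotations. The iteration formula then reads as follows.

\medskip

{\bf Theorem 2.4.} (cf. Theorem 8.3.1 and Chapter 12 of \cite{Lon02}) {\it For every closed geodesic $c$ on a simply connected Besse manifold there are $\ep_1,\dots,\ep_{N-1}\in[0,1)$ with $\nu(c)=2\#\{j\mid\ep_j=0\}$ and
\begin{equation}\label{2.2}
i(c^l)=l\,(i(c)+N-1)-(N-1)-2\sum_{j=1}^{N-1}[l\ep_j],\qquad l\ge1.
\end{equation}
Moreover $i(c^l)\ge i(c)$ and}
\begin{equation}\label{2.3}
\hat i(c)-(N-1)\le i(c)\le i(c)+\nu(c)\le\hat i(c)+N-1 .
\end{equation}

\subsection{Loop spaces of the models}

Let $M$ be homotopy equivalent to a model $X$ with $N\ge3$. A smooth homotopy equivalence induces an $O(2)$-map of loop spaces which commutes with iteration. Hence the cohomology of $(\Lm,\Lm^0)$ can be computed on $X$. For pairs of sublevel sets, $H^+$ denotes the sum of the cohomology groups of degree $\equiv d-1\pmod 2$, and $H^-$ the sum of the others. Let $\Om$ be the based loop space.

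We regard $x$ as a class on $\Lm$ by evaluation at $0$. Let $\bar x$, of degree $d-1$, be the integral over $S^1$ of the pull-back of $x$ to $S^1\times\Lm$. This class vanishes on $\Lm^0$. It is $S^1$-equivariant, and $\iota$-equivariant modulo $2$. Under $l$-fold iteration it pulls back to $l\bar x$.

\medskip

{\bf Lemma 2.5.} (cf. \cite{Zil77}, \cite{VS76}, \cite{Rad89}) {\it (i) $H_j(\Om;\Z)=\Z$ for $j\ge0$ with $j\equiv0$ or $d-1\pmod D$, and the other groups vanish. Every class in $H^j(\Om;\Q)$ with $j\equiv d-1\pmod 2$ extends to $\Lm$.

(ii) The standard metric has one critical manifold $T^1X$ of index $I_L$ for each $L\ge1$, and
$$H^*(\Lm,\Lm^0;\Z)\cong\bigoplus_{L\ge1}H^{*-I_L}(T^1X;\Z).$$
The Thom classes $\omega_L$ extend to $\Lm$, and $\omega_1=\pm\bar x$. For even $d$, $H^{\rm even}(T^1X;\Z)=\Z[x]/(x^{n+1},(n+1)x^n)$.

(iii) $H^-_{S^1}(\Lm,\Lm^0;\Q)=0$. The first non-zero Betti number of $H^*_{S^1}(\Lm,\Lm^0;\Q)$ is $1$, in degree $d-1$. For $X=S^3$ the Betti number in degree $4$ is $2$.}

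\medskip

Next let $X=\CP^n$. A {\it weight} is an integer $i=m(n+1)+j$ with $m\ge0$ and $1\le j\le n$.

\medskip

{\bf Lemma 2.6.} (cf. \cite{VS76}, \cite{Hep09}, \cite{CL11}) {\it With $n+1$ inverted, $H^*(\Lm,\Lm^0)$ is free on classes $g_i$ of degree $2nm+2j-1$, one for each weight, and classes $\eta_i$ of degree $2nm+2j$, one for each weight $i>n+1$. The equivariant class $\sigma_i=\tr(\eta_i)$ restricts to $\pm i\,g_i$. We have $\iota^*g_i=(-1)^{m+1}g_i$. A self-map of $\CP^n$ with $x\mapsto ax$ multiplies $g_i$ and $\eta_i$ by $a^i$.}

\medskip

In the Sullivan model, $g_i$ and $\eta_i$ have leading terms $x^{j-1}\bar x\,\bar y^m/m!$ and $x^j\bar y^m/m!$, where $\deg\bar y=2n$.

\medskip

{\bf Lemma 2.7.} {\it Let $X=\HP^2$ or $\CaP^2$. Then $H^*_\iota(\Lm,\Lm^0)=\bigoplus_{L\ge1}R_L$, where $R_L$ is an $\F_2[x,w]$-submodule which vanishes outside the degrees $I_L,\dots,I_L+2N-1$. The class $\bar x$ lies in $R_1$, and acts on $R_L$ as $Lw^{d-1}$. Every class in $H^+(\Lm,\Lm^0;\F_2)$ is the restriction of a class in $H_\iota^*(\Lm,\Lm^0)$.}

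\medskip

{\bf Proof.} We use the standard metric. The $L$-th critical manifold contributes $H^*(T^1X/\iota;\F_2)\,\omega_L$, and $H^*(T^1X/\iota;\F_2)=\F_2[x,w]/(x^3,r)$ with $\deg r=N$. The higher critical manifolds have index at least $I_L+D$, so $\omega_L$ extends equivariantly to $\Lm$. Since $N<D$, the extension is annihilated by $r$. Let $R_L$ be the module it generates. This gives the direct sum. The last assertion follows from Lemma 2.5(ii).

On the first critical manifold, $\bar x=\omega_1$ restricts to the Euler class of the negative bundle. Over $T^1S^d/\iota$, where $S^d\subset X$ is a projective line, that bundle is the orthogonal complement of the tautological line in $TS^d$. Its Euler class is therefore $w^{d-1}$. So $\bar x$ restricts to $Lw^{d-1}$ on the $L$-th critical manifold. As $d-1<D$, it follows that $\bar x\,\omega_L=Lw^{d-1}\omega_L$. \hfill\hb

\section{Proof of Theorem 1.1}

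Throughout this section we assume

\medskip

{\bf (BM)} {\it $M$ is homotopy equivalent to a model $X$ with $N\ge3$, and $g$ is a Besse metric on $M$.}

\medskip

At a common period, every geodesic has a conjugate point of multiplicity $N-1$. So all geodesics have the same number of conjugate points in one period. We choose a common period for which this number is a multiple $kD$ of $D$, and we rescale $g$ so that this period is $k$. Then
\begin{equation}\label{3.1}
\hat i(c)=D\,|c|\qquad\mbox{for every closed geodesic }c .
\end{equation}

{\bf Claim 1.} {\it For $a\in k\N$, the map $H_j(\Om^a;\Z)\to H_j(\Om;\Z)$ is bijective for $j\le aD$, and $H_j(\Om^a;\Z)=0$ for $j>aD$.}

\medskip

Let $q$ be the base point. For a geodesic loop at $q$ shorter than $a$, index plus nullity is at most $aD-(N-1)$. A loop longer than $a$ has index at least $aD$. The loops of length $a$ form a non-degenerate critical sphere $S^{N-1}$ of index $aD-(N-1)$. As $N\ge3$, the groups $H_j(\Om^a)$ vanish for $j=aD-1$ and for $j>aD$, and the map is bijective for $j<aD$. Also $H_{aD}(\Om^a)\cong\Z$, with a generator that restricts to the fundamental class of the negative disc bundle over the sphere.

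Let $\Sigma$ be this generator for $a=k$, and let $\cal D$ be the corresponding disc bundle. We show that the Pontryagin product with $\Sigma$ is an isomorphism $H_j(\Om)\to H_{j+kD}(\Om)$ for $j\ge0$. Then $\Sigma^{a/k}$, which is carried by $\Om^a$, generates $H_{aD}(\Om)\cong\Z$, and the claim follows.

Choose $q'\ne q$ which is not conjugate to $q$, and let $P\simeq\Om$ be the space of paths from $q$ to $q'$. Concatenate paths with times proportional to their levels, so that levels add. The geodesics in $P$ longer than $k$ are exactly the paths $\gamma^+=c_v*\gamma$. Here $\gamma\in P$ is a geodesic with initial direction $v$, and $c_v$ is the closed geodesic of length $k$ in that direction. The index of $\gamma^+$ exceeds that of $\gamma$ by $kD$.

Let $t=|\gamma|$, and let ${\cal D}_\gamma$ be an unstable disc of $\gamma$. To compute the class of $\Sigma*{\cal D}_\gamma$ in $H_*(P^{t+k},P^{(t+k)-})$, we may move the concatenation time to the constant $k/(k+t)$. This does not raise the top level $t+k$ or create new points on it. The points on the top level are the paths $c_{v'}*\gamma$, and only $\gamma^+$ among them is critical. Near $\gamma^+$ the cycle is the embedded manifold ${\cal D}\times{\cal D}_\gamma$. Its dimension is the index of $\gamma^+$, and the Hessian is negative semi-definite on it. So it meets the local stable manifold of $\gamma^+$ only at $\gamma^+$, and transversally. Thus $\Sigma*{\cal D}_\gamma$ is, up to sign, the generator belonging to $\gamma^+$.

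By the five lemma, multiplication by $\Sigma$ gives $H_j(P)\cong H_{j+kD}(P,P^k)$. The cells of $P^k$ have dimension at most $kD-2$, so the last group is $H_{j+kD}(P)$. This proves Claim 1.

\medskip

{\bf Claim 2.} {\it If $0\le a<b$ are multiples of $k$, then $H^-(\Lm^b,\Lm^a;\Z)$ is torsion-free.}

\medskip

For small $\ep>0$, no geodesic loop at any point has length in $(a,a+\ep]$ or $(b,b+\ep]$. Pass to the usual manifold of broken geodesics. By Ehresmann's theorem, evaluation at $0$ then makes $(\Lm^{b+\ep},\Lm^{a+\ep})$ a bundle pair over $M$. By Claim 1 its spectral sequence has
$$E_2=H^*(M;\Z)\otimes\bigoplus_{aD<j\le bD}H^j(\Om;\Z),$$
a free abelian group. Write $E_2=E_2^+\oplus E_2^-$ according to the parity of the total degree.

The part $E_2^+$ is generated over $H^{\rm even}(M)$ by the fibre classes of degree $\equiv d-1\pmod2$. By Lemma 2.5(i) and the inequality $N<D+d$, the only differential which can be non-zero on such a class is the $d$-th. It is the first differential of the sequence, so it can be read off from the spectral sequence of $\Lm\to M$. There it vanishes, because the class extends rationally and the target is torsion-free. Hence all differentials vanish on $E^+$. So $E_\infty^-$ is a subgroup of $E_2^-$, and Claim 2 follows.

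\medskip

{\bf Claim 3.} {\it For all $0\le s<t\le\infty$, we have $H^-_{S^1}(\Lm^t,\Lm^s;\Z)=0$, and $H^-(\Lm^t,\Lm^s;\Z)$ is torsion-free.}

\medskip

By (\ref{2.3}) and (\ref{3.1}) it suffices to treat finite $t$. First let $s$ and $t$ be multiples of $k$. By Theorem 2.2 and Lemma 2.5(iii), $H^-_{S^1}(\Lm^t,\Lm^s;\Z)$ is a torsion group. By Claim 2 it restricts to zero in ordinary cohomology. By (\ref{2.1}) every element of it is then divisible by $u$, so it vanishes.

Now fix a prime $p$ and use coefficients in $\Z_{(p)}$. Suppose that $H^-_{S^1}(\Lm^{pt},\Lm^{ps})=0$, and put $Z=(\Lm^t,\Lm^s)$. We deduce both assertions for $Z$.

Let $K=H^*_{S^1}(Z)$, and write $v$ for the generator of $H^2(BS^1)$ acting on $K$. Let $Z'$ be the same pair with the circle acting at $p$ times the speed. This is the $\Z_p$-fixed set of $(\Lm^{pt},\Lm^{ps})$. The Borel construction of $Z'$ is the circle bundle with Euler class $v-pu$ over the product of the Borel construction of $Z$ with $BS^1$. By Proposition 2.3(i), $H^-_{S^1}(Z')[u^{-1}]=0$. So the Gysin sequence of this circle bundle shows that
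$$v-pu\ \mbox{ is surjective on }K^-[u^{\pm1}]\mbox{ and injective on }K^+[u^{\pm1}].$$
Surjectivity gives $K^-/(v,p)K^-=0$, and hence $K^-=0$ by Nakayama's lemma. Then $H^-(Z)$ is the kernel of $v$ on $K^+$, by (\ref{2.1}). An element of order $p$ in this kernel would be annihilated by $v-pu$. So $H^-(Z)$ is torsion-free.

Finally, arbitrary $s$ and $t$ can be increased slightly, without changing the cohomology, so that $p^rs$ and $p^rt$ are multiples of $k$ for some $r\ge1$. Applying the last step $r$ times gives the claim over $\Z_{(p)}$. Since $p$ was arbitrary, Claim 3 is proved.

\medskip

Put $\cH=H^*_{S^1}(\Lm,\Lm^0;\Z)$. By Claim 3, the equivariant exact sequences of triples of sublevel sets break into short exact sequences. Thus the Morse inequalities are identities over $\Z$. Moreover $H^+=H_{S^1}^*/uH_{S^1}^*$ for every pair of sublevel sets. In particular, the maps
\begin{equation}\label{3.2}
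\cH\to H^*_{S^1}(\Lm^t,\Lm^0;\Z),\qquad H^+(\Lm,\Lm^0;\Z)\to H^+(\Lm^t,\Lm^0;\Z)
\end{equation}
are onto. Every critical component has index $\equiv d-1\pmod 2$. Its equivariant integral cohomology vanishes in odd degrees, and its ordinary integral cohomology is torsion-free in odd degrees.

\medskip

{\bf Claim 4.} {\it Exactly one critical component $C$ has index $d-1$, and all others have larger index. The group $O(2)$ preserves $C$ and acts freely on it. In particular $C$ is not an $\F_2$-homology sphere.}

\medskip

Each component contributes to $\cH\otimes\Q$ in the degree of its index. So the first assertion follows from Lemma 2.5(iii). By uniqueness, $\iota C=C$. If $\gamma^m\in C$ with $m\ge2$, then $i(\gamma)\le d-1$, and $\gamma$ lies in a second such component at a lower level. So $C$ consists of prime geodesics, and $O(2)$ acts freely. The last assertion follows from Proposition 2.3(ii).

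\medskip

Let $t_1$ be the level of $C$, let $\dim C=2b+1$, and fix $c\in C$. By (\ref{2.2}) and (\ref{3.1}),
\begin{equation}\label{3.3}
i(c^l)=I_l-2A(l),\qquad A(l)=\sum_j[l\ep_j],\qquad t_1=1-\frac2D\sum_j\ep_j ,
\end{equation}
where exactly $N-1-b$ of the $\ep_j$ are non-zero. Denote by $C^{(l)}$ the critical component which contains the $l$-th iterates of $C$. It is $\iota$-invariant.

If $b=N-1$, then $C=T^1M$ and $g$ is Zoll. We therefore assume
\begin{equation}\label{3.4}
b<N-1,\qquad\mbox{and hence}\qquad t_1<1,
\end{equation}
and derive a contradiction in each of three cases.

\medskip

{\bf Case 1.} {\it $X=S^3$.}

\medskip

Here $D=4$. By Claim 4, $C$ is not a circle, so $b=1$. The surface $C/S^1$ has no cohomology in odd degrees, so it is a sphere. The Euler number $e>0$ of $C\to C/S^1$ is even, again by Claim 4. There is one non-zero $\ep_j=\ep$, and
$$i(c^l)=4l-2-2[l\ep],\qquad t_1=1-\ep/2>1/2 .$$
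The manifold $C$ contributes rank one to $\cH^4$. By Lemma 2.5(iii), there is exactly one component $C'$ of index $4$. It is $\iota$-invariant.

\medskip

{\bf Step 1.} {\it The case $\ep<1/2$ is impossible.}

\medskip

In this case $i(c^l)\ge6$ for $l\ge2$. As in Claim 4, $C'$ consists of prime geodesics and $O(2)$ acts freely on it. So $C'$ is not a circle, and it is disjoint from $C$ in $T^1M$. Hence $\dim C'=3$, and $C'/S^1$ is a sphere. Let $e'\ge1$ be the Euler number of $C'\to C'/S^1$, and let $t_2$ be the level of $C'$. By (\ref{2.2}), the mean index on $C'$ is $6-2\ep'$ for some $\ep'<1$. So $t_2>1$.

Let $B$ be the orbit space of the geodesic flow, a closed symplectic orbifold of dimension four. Let $\alpha$ be the contact form on $T^1M$ and $\xi=\ker\alpha$. The bundle $\det\xi$ is trivial on $T^1M$. Hence the real first Chern class of $\xi$ on $B$ is $\kappa[d\alpha]$, where $2\kappa$ is the mean index per unit length. By (\ref{3.1}), $\kappa=2$.

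The sphere $C/S^1$ has $d\alpha$-area $et_1$. Along it, $\xi$ is the sum of the tangent bundle and the normal bundle. So the normal bundle has degree $2et_1-2$. This is positive, as $e\ge2$ and $t_1>1/2$. In the same way, the normal bundle of $C'/S^1$ has degree $2e't_2-2>0$. Thus $B$ contains two disjoint surfaces of positive self-intersection.

Since $T^1M\simeq S^2\times S^3$, the Betti numbers of $B$ are $1,0,2,0,1$. Therefore $B$ has signature $2$. On the other hand, $\iota$ acts freely on $B$ and preserves the orientation. Its Lefschetz number is zero, so $\iota^*=-1$ on $H^2(B;\Q)$, and $B/\iota$ has signature zero. The signature of an orbifold is given by a local formula \cite{Kaw78}, so it doubles under the free covering $B\to B/\iota$. This is a contradiction.

\medskip

{\bf Step 2.} {\it The case $\ep\ge1/2$ is impossible.}

\medskip

Now $i(c^2)=4$, so $C'=C^{(2)}$. We first use the standard metric to describe $\cH^4$. Its first critical manifold has quotient $S^2\times S^2$, with Euler class $h_1+h_2$, where $h_1,h_2$ is the standard basis of $H^2$. Its second critical manifold has index $6$. So $\cH^4$ is free on $h_1\bar x$ and $h_2\bar x$. The class $\sigma=\tr(x\bar x)$ equals $\pm(h_1-h_2)\bar x$, since $x$ generates $H^3(T^1S^3)$. Hence
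\begin{equation}\label{3.5}
u\sigma=0,\qquad\sigma\equiv u\bar x\not\equiv0\pmod{2\cH}.
\end{equation}

Return to $g$, and let ${\cal I}=H^*_{S^1}(\Lm,\Lm^{2t_1-};\Z)\subset\cH$. Below the level $2t_1$, the only component of index at most $4$ is $C$. So $\cH^4/{\cal I}^4=H^2(C/S^1)\cong\Z$, and $u\bar x$ maps to the even number $\pm e$. Let $\tau$ generate ${\cal I}^4$. It restricts to a Thom class of $C'$. By (\ref{3.5}), $\tau\equiv u\bar x\equiv\sigma\pmod{2\cH}$. Therefore $u\tau=2z$ for some $z\in\cH^6$.

The group $\cH^6/{\cal I}^6$ is torsion-free. Indeed, $C$ contributes nothing to it, and a component of index $6$ contributes a copy of $\Z$. Hence $z\in{\cal I}$. Now restrict to the negative bundle over the orbit of $c^2$, whose isotropy group is $\Z_2$. We find that $u$ is divisible by $2$ in $H^2(B\Z_2;\Z)=\Z/2$. This is false, and Case 1 is complete.

\medskip

{\bf Case 2.} {\it $X=\HP^2$ or $\CaP^2$.}

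\medskip

Here $d\in\{4,8\}$, $N=2d$ and $D=3d-2$.

\medskip

{\bf Step 3.} {\it In $H^*(C/\iota;\F_2)$ we have $w^{d-1}\ne0$. If $\dim C\le3d-3$, then $b\ge d-1$, and $\beta w^{d-1}\ne0$ for $\beta=x$ or $\beta=w^d$.}

\medskip

Let $t$ be the first level which contains a component of index less than $I_2$. In degrees less than $I_2$, the pairs $(\Lm^t,\Lm^{t-})$ and $(\Lm^t,\Lm^0)$ have the same cohomology. By (\ref{3.2}) and Lemma 2.5(ii), its $H^+$ part is spanned by $\bar x$, $x\bar x$ and the $3$-torsion class $x^2\bar x$. So $\bar x$ is non-zero there, and $t=t_1$. It follows that, in even degrees less than $D$, the cohomology $H^*(C;\Z)$ is spanned by $1,x,x^2$, and $H^*(C;\F_2)$ is spanned by $1,x$.

If $2b<d$, Poincar\'e duality would make $C$ an $\F_2$-homology sphere. So $2b\ge d$. The manifold $C/S^1$ is symplectic, and $u$ is a multiple of its symplectic class. Hence $u^i$ has infinite order for $i\le b$. For $2i<d$ the group $H^{2i}(C/S^1;\Z)$ is generated by $u^i$, so $u$ is injective on it. By (\ref{2.1}), $H^j(C;\Z)=0$ for $0<j<d$. Therefore
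\begin{equation}\label{3.6}
H^j(C;\F_2)=0\qquad\mbox{for }0<j<d-1,
\end{equation}
and the Gysin sequence of $C\to C/\iota$ gives $w^{d-1}\ne0$.

We will use the following consequence of that Gysin sequence, valid for any pair $Z$ with an involution:
\begin{equation}\label{3.7}
\dim H^*_\iota(Z)<\infty\quad\Longrightarrow\quad\dim H^*(Z;\F_2)=2\dim\big(H_\iota^*(Z)/wH_\iota^*(Z)\big).
\end{equation}
Here $H_\iota^*(Z)/wH_\iota^*(Z)$ is the image of $H^*_\iota(Z)$ in $H^*(Z;\F_2)$.

Suppose that $\dim C\le3d-3$. Then $H^{\rm even}(C;\F_2)$ is spanned by $1$ and $x$, and $x\ne0$ by Claim 4. By duality and (\ref{3.6}), $\dim C-d\ge d-1$. That is, $b\ge d-1$. By (\ref{3.7}), the classes $1$ and $x$ generate $H^*(C/\iota;\F_2)$ over $\F_2[w]$. The top class of $C/\iota$ has degree at least $2d-1$. So it is a multiple of $w^{2d-1}$ or of $xw^{d-1}$. This proves Step 3.

\medskip

{\bf Step 4.} {\it For every critical level $t$, the map $H^*_\iota(\Lm,\Lm^{t-})\to H_\iota^*(\Lm,\Lm^0)$ is injective, and the map $H^*_\iota(\Lm,\Lm^{t-})\to H_\iota^*(\Lm^t,\Lm^{t-})$ is onto.}

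\medskip

It suffices to show that $H_\iota^*(\Lm,\Lm^0)\to H_\iota^*(Z)$ is onto for every $Z=(\Lm^t,\Lm^0)$ with $t<\infty$. The critical manifolds have odd dimension, and $\iota$ acts freely on them. So $H^*_\iota(Z)$ has finite dimension, and $H^+(Z;\F_2)$ has half the dimension of $H^*(Z;\F_2)$.

Since $H^-(Z;\Z)$ is torsion-free, $H^+(Z;\F_2)$ is the reduction of $H^+(Z;\Z)$. By (\ref{3.2}) and Lemma 2.7, each of its classes comes from $H^*_\iota(\Lm,\Lm^0)$. By (\ref{3.7}), these classes span $H^*_\iota(Z)/wH^*_\iota(Z)$. Nakayama's lemma finishes the step.

\medskip

{\bf Step 5.} {\it The first drop of the index gives a contradiction.}

\medskip

By (\ref{3.4}) there is a least $l$ with $A(l)>0$. For this $l$ every $[l\ep_j]$ is at most $1$, so
\begin{equation}\label{3.8}
A(l)\le 2d-1-b .
\end{equation}
Put $t=lt_1$. Restrict to the level $t$, apply the Thom isomorphism of $C^{(l)}$, and pull back by the iteration $C\to C^{(l)}$. This defines an $\F_2[x,\bar x,w]$-linear map
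$$\rho:H_\iota^*(\Lm,\Lm^{t-})\to H^*(C/\iota;\F_2).$$

The class $\bar x$ restricts to the Thom class of $C$, and $\bar x^2=w^{d-1}\bar x$ by Lemma 2.7. So $\bar x=w^{d-1}$ on $C$. Consequently $\bar x$ acts on the target of $\rho$ as $lw^{d-1}$.

By Step 4, the source of $\rho$ is a submodule of $\bigoplus R_L$, and it contains a class $\tau$ of degree $I_l-2A(l)$ with $\rho(\tau)=1$. Write $\tau=\sum\tau_L$ with $\tau_L\in R_L$. For degree reasons, only $L\le l-1$ occur. By Lemma 2.7,
$$\tau':=\big(\bar x+(l+1)w^{d-1}\big)\tau=w^{d-1}\sum_{L\le l-2,\ L\equiv l\ ({\rm mod}\ 2)}\tau_L ,\qquad\rho(\tau')=w^{d-1}.$$

Let $\beta$ be a monomial in $x$ and $w$ with $\beta w^{d-1}\ne0$ on $C/\iota$. Then $\beta\tau'$ is a non-zero element of $\bigoplus_{L\le l-2}R_L$. Its degree is therefore at most $I_{l-2}+2N-1$, which means that
\begin{equation}\label{3.9}
2A(l)\ge3d-4+\deg\beta .
\end{equation}

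If $\dim C\ge3d-1$, take $\beta=1$. Then (\ref{3.8}) and (\ref{3.9}) give $3d-4\le2A(l)\le d$. If $\dim C\le3d-3$, take $\beta$ of degree $d$ as in Step 3. Then they give $4d-4\le2A(l)\le2d$. Both are impossible for $d\ge4$. As $\dim C$ is odd, Case 2 is complete.

\medskip

{\bf Case 3.} {\it $X=\CP^n$ with $n=2$ or $3$.}

\medskip

Here $D=N=2n$. Steps 6--8 are valid for every $n\ge2$. The reversal acts on $S^1$-equivariant cohomology, with $\iota^*u=-u$. Put $Q_t=H^*_{S^1}(\Lm^t,\Lm^0;\Q)$, which is a quotient of $\cH\otimes\Q$.

Choose rational equivariant lifts of $g_1,\dots,g_n$ on which $\iota^*=-1$. Let $F$ be the $\Q[u]$-module they generate. By (\ref{2.1}) and Lemma 2.6, the kernel of $u$ on $\cH\otimes\Q$ is spanned by the $\sigma_i$, and it injects into ordinary cohomology. Hence $F$ is free of rank $n$, and
$$\cH\otimes\Q=F\oplus\bigoplus_{i>n+1}\Q\sigma_i,\qquad\iota^*\sigma_i=(-1)^{m+1}\sigma_i\quad\mbox{for } i=m(n+1)+j .$$

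{\bf Step 6.} {\it Suppose that $(n+1)t\notin\Z$. Then $Q_t$ is generated by $F$ and the $\sigma_i$ with $i<(n+1)t$, and all these $\sigma_i$ are non-zero in $Q_t$.}

\medskip

Take a prime $p$ which is large in terms of $t$ and $n$, and such that $H^*(\Lm^t,\Lm^0;\Z)$ has no $p$-torsion. We use coefficients in $\F_p$, and put $Z=(\Lm^{pt},\Lm^0)$.

For any $S^1$-pair, $H^*_{\Z_p}$ is free over $H^*_{S^1}$ on $1$ and the generator $\theta$ of $H^1(B\Z_p)$. Restricting to $\Z_p$-fixed loops and dividing by $\theta$ gives compatible $u$-linear maps
$$\Phi:H^*_{S^1}(\Lm,\Lm^0)\to H^*(\Lm,\Lm^0)[u],\qquad\Phi_Z:H^*_{S^1}(Z)\to H^*(\Lm^t,\Lm^0)[u].$$
By Proposition 2.3(i), $\Phi_Z$ becomes an isomorphism when $u$ is inverted. On a pair with trivial $\Z_p$-action every class lifts equivariantly, so $\tr=0$ there. Hence $\Phi\circ\tr=0$.

Let $a$ be a primitive root modulo $p$. A self-map of $M$ with $x\mapsto ax$ acts on the source and target of $\Phi$ and commutes with $\Phi$. Say that a class has {\it type $i$} if it lies in the generalized eigenspace of $a^i$. Types are defined modulo $p-1$. Since $p$ is large, all $g_i$ and $\eta_i$ with $i\ge p-1$ vanish on $\Lm^t$ for degree reasons.

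The module $\cH/p\cH=H^+_{S^1}(\Lm,\Lm^0)$ is generated by lifts $\tilde g_i$ of the $g_i$, with $\tilde g_i$ of type $i$. If $i>n+1$ and $p\nmid i$, we take $\tilde g_i=\pm\sigma_i/i$. These lifts are annihilated by $u$ and by $\Phi$.

{\it Generation.} By (\ref{2.3}) and (\ref{3.1}), $H^*(Z)$ vanishes above degree $ptD+N$. So $H^+_{S^1}(Z)$ is generated by the $\tilde g_i$ of at most this degree. These have $i\le p(n+1)t+O(1)$, where the error does not depend on $p$. Only those with $i\le n$, or with $i=pi'$, can have non-zero image under $\Phi_Z$. In the second case $i'<(n+1)t$, as $p$ is large. The class $\tilde g_{pi'}$ has type $i'$, so its image is a multiple of $g_{i'}$. Likewise, for $i\le n$ the image of $\tilde g_i$ is a multiple of $g_i$.

Thus $H^+(\Lm^t,\Lm^0)$ is spanned by the $g_i$ with $i\le n$ or $i<(n+1)t$. By the choice of $p$ the same is true over $\Q$. Since $H^+(\Lm^t,\Lm^0;\Q)=Q_t/uQ_t$, the first assertion follows.

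{\it Non-vanishing.} Let $i$ be a weight with $n+1<i<(n+1)t$. Modulo $p$, the class $\sigma_{pi}$ restricts to zero in ordinary cohomology. So it equals $uy$ for some $y$ of type $i$. The class $y$ is a combination of the $\tilde g_{i'}$ with $i'=i+r(p-1)$ and $0\le r<i$. These $i'$ exceed $n+1$ and are prime to $p$. Hence $uy=0$, that is, $\tr(\eta_{pi})=0$.

So $\eta_{pi}$ has an equivariant lift $\tilde\eta$ of type $i$. Its degree is less than $ptD-N$. By (\ref{2.3}) and (\ref{3.1}), it is non-zero on $Z$. By Claim 3, every class in $H^+(Z)$ lifts equivariantly, so $u$ is injective on $H^-_{S^1}(Z)$. Therefore $\Phi_Z(\tilde\eta)\ne0$. This class is a multiple of $\eta_i$, so $\eta_i$ is non-zero on $\Lm^t$, modulo $p$ and hence rationally. By Claim 3, $\tr$ is injective on $H^-(\Lm^t,\Lm^0;\Q)$. Thus $\sigma_i\ne0$ in $Q_t$, and Step 6 is proved.

\medskip

The {\it sign} of an $\iota$-invariant critical component is the eigenvalue of $\iota^*$ on its Thom class. We will use the following count. Let $G$ be a finitely generated free graded $\Q[u]$-module with an involution anti-commuting with $u$, and let $G'$ be an invariant graded submodule of finite codimension. Let $\chi(G)$ be the trace of the involution on $G/uG$. The graded trace on $G$ is the graded trace on $G/uG$ divided by $1+T^2$, where $T$ records the degree. Setting $T=1$ gives
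\begin{equation}\label{3.10}
{\rm trace}\,(G/G')=\tfrac12\big(\chi(G)-\chi(G')\big).
\end{equation}

{\bf Step 7.} {\it An invariant component at level $t$ has sign $(-1)^L$ if $|t-L|<\frac1{n+1}$ for an integer $L\ge1$. It has sign $-1$ if $t<1+\frac1{n+1}$.}

\medskip

In the second situation put $L=1$. Let $s$ be a regular level in the stated range with $(n+1)s\notin\Z$. The involution $\iota$ acts freely on the quotient of each critical set by $S^1$, and this quotient has rational cohomology only in even degrees. By the Lefschetz theorem and perfectness, $\iota^*$ has trace zero on $Q_s$.

Let $S_s\subset Q_s$ be the span of the $\sigma_i$ with $i<(n+1)s$. They have distinct degrees, so by Step 6 they form a basis of $S_s$. They are the $\sigma_i$ with $1\le m\le L-1$. The trace of $\iota^*$ on $S_s$ is therefore $n$ for even $L$, and $0$ for odd $L$.

By Step 6 we can write $Q_s/S_s=F/F_s$, where $F_s$ is free of rank $n$. Since $\chi(F)=-n$, formula (\ref{3.10}) gives $\chi(F_s)=(-1)^Ln$. So $\iota^*=(-1)^L$ on $F_s/uF_s$.

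Take such levels $s<t<s'$ close to $t$. The map $S_{s'}\to S_s$ is bijective. Hence
$$H^*_{S^1}(\Lm^t,\Lm^{t-};\Q)=\ker(Q_{s'}\to Q_s)\cong F_s/F_{s'}.$$
A Thom class is not divisible by $u$ in this module, so its eigenvalue is $(-1)^L$.

\medskip

{\bf Step 8.} {\it The component $C^{(l)}$ has sign $(-1)^l$.}

\medskip

Let $\tilde\Lm\to\Lm$ be the double cover consisting of loops with a spanning disc, where two discs are identified if $x$ is even on the sphere they form. Let $J$ be its deck transformation. The group $O(2)$ acts on $\tilde\Lm$ through its action on the disc, and commutes with $J$. Let $\cal L$ be the associated rational local system of rank one.

We have $\Om\simeq S^1\times\Om S^{2n+1}$, and $\cal L$ is non-trivial on the first factor. So $H^*(\Lm;{\cal L})=0$. It follows that
$$G:=H^*_{S^1}(\Lm,\Lm^0;{\cal L})\cong H^{*-1}(M;\Q)[u].$$
This module is free of rank $n+1$, and $\chi(G)=n+1$.

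The cover is classified by $\bar x$ modulo $2$. By Claim 3, the equivariant class $\bar x$ of degree one vanishes on each critical component. So $\cal L$ is trivial there, and all twisted critical groups lie in odd degrees. Hence the energy is also perfect with coefficients in $\cal L$, and $H^*_{S^1}(\Lm^s,\Lm^0;{\cal L})=G/G_s$ for a submodule $G_s$ of rank $n+1$. As before, $\iota^*$ has trace zero on this quotient. By (\ref{3.10}), $\iota^*=+1$ on $G_s/uG_s$. So the twisted Thom class of every invariant component has eigenvalue $+1$.

Consequently, an invariant component has sign $+1$ if $\iota$ preserves the two sheets of $\tilde\Lm$ over it, and sign $-1$ if $\iota$ exchanges them. Since $t_1<1$, the component $C$ has sign $-1$ by Step 7. So a section $\zeta$ over $C$ satisfies $\iota\circ\zeta=J\circ\zeta\circ\iota$. The $l$-fold iteration lifts to $\tilde\Lm$, by taking $l$-fold branched covers of discs. This lift commutes with $\iota$ and carries $J$ to $J^l$. Therefore $\iota$ exchanges the sheets over $C^{(l)}$ exactly when $l$ is odd. This proves Step 8.

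\medskip

Now let $n\le3$ and put $\delta=1-t_1>0$. The component $C^{(2)}$ has sign $+1$, so $2t_1>1$ by Step 7. Thus $\delta<\frac12\le\frac2{n+1}$. Hence there is $l\ge2$ with
$$|lt_1-(l-1)|=|1-l\delta|<\frac1{n+1}.$$
By Step 7 the sign of $C^{(l)}$ is $(-1)^{l-1}$, and by Step 8 it is $(-1)^l$. This contradiction completes Case 3.

In all three cases (\ref{3.4}) is impossible. So $g$ is Zoll, and Theorem 1.1 is proved. \hfill\hb

\medskip

{\bf Remark 3.1.} For $\CP^n$ with $n\ge4$, Steps 7 and 8 show that a Besse metric which is not Zoll has $1-t_1=2j/r<1/2$ for some integer $j\ge1$ and some odd $r\le n+1$. Our argument does not exclude these finitely many values. The first one is $t_1=3/5$ on $\CP^4$.

\end{document}
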